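\documentclass[12pt]{article}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\sm}{\mathsf m}
\newcommand{\sB}{\mathsf B}
\newcommand{\pf}[1]{\noindent\underline{Proof of #1.}\ }
\newcommand{\epf}{\hfill$\square$\medskip}

\title{Strange attractors and universal dynamics for the Boltzmann equation in the Rayleigh--B\'enard problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A hard sphere gas under uniform gravity is confined between two diffusely reflecting horizontal plates at rest, and is heated from below. We show that time-independent plate temperatures can make the Boltzmann equation reproduce any finite-dimensional dynamics. Given a smooth flow on a compact manifold, we find a horizontal period and an arbitrarily small modulation of the critical plate temperatures with the following property. For every small Knudsen number, the equation has an exponentially attracting invariant manifold of nonnegative solutions which carries a $C^1$-small perturbation of the given flow. In particular, the Boltzmann equation has Lorenz attractors, and hyperbolic attractors of arbitrarily large dimension, arbitrarily close to the onset of convection.
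\end{abstract}

\section{Introduction}

This paper concerns the long time behavior of a rarefied gas in a horizontal slab, under gravity, between two plates at rest whose temperatures do not depend on time. When the plates have the same constant temperature, the $H$-theorem rules out recurrent motion. We ask what the Boltzmann equation can do when they do not.

Arkeryd, Esposito, Marra and Nouri \cite{AEMN} treated the first bifurcation. For weak gravity and small Knudsen number they constructed a steady solution close to the convection rolls. They proved its stability under two-dimensional perturbations matched to a Hilbert expansion. Later work near equilibrium covers general domains, see \cite{EGKM,GJZ,Me}. In these results the gas relaxes to a steady state, or to a periodic one if the wall temperature oscillates \cite{DWZ}. Particle simulations of the B\'enard problem display chaotic attractors \cite{SRC}, as one expects from Lorenz \cite{Lo} and Ruelle and Takens \cite{RT}. However, we know of no proof that the Boltzmann equation has a chaotic solution under any time-independent forcing.

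For the fluid equations, Vakulenko \cite{Va} obtained all structurally stable dynamics in an Oberbeck--Boussinesq (O-B) model. He adjusts the viscosity, a distributed heat source, the boundary coefficients and the gravitational field. See also the recent preprint \cite{NS} on chaos in the Navier--Stokes equations. In our problem the Prandtl number is fixed by the collision law and there are no sources in the bulk. We use only the plate temperature, and prove that the kinetic equation itself then displays every finite-dimensional dynamics.

The gas fills $\Omega=(\R^2/\ell\Z^2)\times I$, $I=[-\frac12,\frac12]$. The position is $(x,z)$, the velocity is $v\in\R^3$, and $\nabla=\nabla_{x,z}$. In the scaling of \cite{AEMN} the problem reads
\begin{equation}\label{BE}
\begin{aligned}
&\partial_tF+\frac1\e v\cdot\nabla F-G\partial_{v_z}F=\frac1{\e^2}Q(F,F),\\
&F(t,x,\mp\tfrac12,v)=M_\mp(x,v)\int_{v'_z\lessgtr0}|v_z'|F(t,x,\mp\tfrac12,v')dv',\qquad v_z\gtrless0 .
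\end{aligned}
\end{equation}
Here $Q$ is the symmetrized hard sphere collision operator, $\e$ is proportional to the Knudsen number, $G>0$ is arbitrary, and
$$M_\mp=\frac{e^{-|v|^2/2T_\mp}}{2\pi T_\mp^2},\qquad T_\mp(x)=1\pm\e\Big(\frac\lambda2+b(x)\Big).$$
The classical B\'enard problem is the case $b=0$. The total mass is $|\Omega|$. As $\e\to0$ one is led to the O-B equations
\begin{equation}\label{OB}
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=\hat\eta\Delta u+G\vartheta e_z,\qquad \operatorname{div}u=0,\\
&\partial_t(\vartheta-\tfrac25\bar\vartheta)+u\cdot\nabla\vartheta+\tfrac25Gu_z=\hat\kappa\Delta\vartheta,\\
&u=0,\quad\vartheta=\pm(\tfrac\lambda2+b)\quad\text{at }z=\mp\tfrac12 .
\end{aligned}
\end{equation}
The bar denotes the mean over $\Omega$, and $\hat\eta,\hat\kappa>0$ are the transport coefficients of the gas. The nonlocal term comes from mass conservation, as in \cite{BFO}. Convection sets in at the value $\lambda_c$ given by $G(\lambda_c-\frac25G)=\hat\eta\hat\kappa\,Ra_c$, where $Ra_c$ is the critical Rayleigh number for rigid plates.

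We measure $F$ from a local Maxwellian that satisfies the boundary conditions. Put $M=(2\pi)^{-3/2}e^{-|v|^2/2}$, $\rho_\e=e^{-\e Gz}$, $\vartheta_w=-z(\lambda+2b)$, $T=1+\e\vartheta_w$, and
$$F=F_w+\e\sqrt Mf,\qquad F_w=c_\e\frac{\rho_\e}{T}\,\frac{e^{-|v|^2/2T}}{(2\pi T)^{3/2}},$$
where $c_\e=1+O(\e^2)$ gives $F_w$ the mass $|\Omega|$. Let $|f|(z,v)$ be the $H^2$-norm of $f$ in $x$, and let $w=(1+|v|^2)^2$. We set
$$\|f\|_2^2=\int|f|^2dzdv,\qquad\|f\|_\infty=\sup_{z,v}w|f|,\qquad\|f\|_{(\e)}=\|f\|_2+\e^{2/3}\|f\|_\infty .$$
The phase space $\cX$ consists of the Borel functions with $\|f\|_\infty<\infty$ and $\int\sqrt Mf\,dxdzdv=0$, with the norm $\|\cdot\|_{(\e)}$. Solutions are mild solutions, and $S_\e(t)f_0$ is the solution with datum $f_0$.

The proof has a hydrodynamic and a kinetic part. For suitable $\ell$ there are arbitrarily many marginal modes at $\lambda=\lambda_c$. A modulation $b$ of size $\delta$ couples their amplitudes through a matrix of size $\delta^2$. The main point is that a large block of this matrix can be prescribed, including its antisymmetric part, which destroys the gradient structure. That part comes from the vertical vorticity generated by $b$. We detect it, for every Prandtl number, by a pole at complex wave vectors. Modulated plates were studied in \cite{KP}, and the non-variational role of vertical vorticity goes back to \cite{SZ}. The realization of vector fields on center manifolds is due to Pol\'a\v cik \cite{Po}, and the fast--slow reduction in Theorem \ref{fluid} follows an idea of Vakulenko \cite{Va}.

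To carry chaotic motion to the kinetic level it is not enough to approximate individual solutions. We prove instead that $S_\e(t)$ converges to the O-B solution map in the $C^1$ operator sense, on balls of $\cX$ and at any Rayleigh number (Theorem \ref{conv}). No expansion and no boundary layers are used. The estimates combine a Fourier method in the spirit of \cite{Ma,AEMN} with the $L^2$--$L^\infty$ method of \cite{Guo,EGKM}. Acoustic waves are eliminated because they cannot satisfy the wall conditions, a mechanism known from \cite{DGLM,JM}. The passage from the linear to the nonlinear problem is modelled on \cite{BU}.

Our main result is the following.

\begin{theorem}\label{main}
Let $G>0$ and $\lambda=\lambda_c$. Let $X$ be a smooth vector field on a compact connected manifold $\cM$ without boundary, and let $\eta>0$. There are a period $\ell$, a trigonometric polynomial $b_1(x)$ and a constant $b_2$ with the following property. For each sufficiently small $\delta>0$ there are $\e_0,r_0,c,C>0$ such that, for $b=\delta b_1+\delta^2b_2$ and all $0<\e\le\e_0$:

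\noindent{\rm(i)} There are a $C^1$ embedding $j_\e:\cM\to\cX$ and a $C^1$ vector field $X_\e$ on $\cM$, with $\|X_\e-X\|_{C^1}<\eta$, such that for every orbit $\dot y=X_\e(y)$ the function
$$F(t)=F_w+\e\sqrt M\,j_\e(y(\delta^2t)),\qquad t\in\R,$$
is a nonnegative solution of \eqref{BE}.

\noindent{\rm(ii)} If $f_0\in\cX$ is at distance $d\le r_0$ from $j_\e(\cM)$, then $S_\e(t)f_0$ exists for all $t\ge0$, and for some orbit $y$ of $X_\e$
$$\|S_\e(t)f_0-j_\e(y(\delta^2t))\|_{(\e)}\le Cd\,e^{-ct}.$$
The corresponding $F$ is nonnegative if it is so at $t=0$.

\noindent{\rm(iii)} Finitely many linear functionals of the density, momentum and energy fields, independent of $\e$, embed $j_\e(\cM)$ in a Euclidean space.
\end{theorem}

In (ii) the perturbations are three-dimensional and need not satisfy any compatibility condition. By (ii), an attractor of $X_\e$ is an attractor in $\cX$. By (iii), its dynamics is visible in the macroscopic fields. Hyperbolic attractors and geometric Lorenz attractors \cite{GW,MPP} persist under $C^1$ perturbations, so we obtain at once:

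\begin{corollary}
There are time-independent plate temperatures, arbitrarily close to the uniform critical ones, for which \eqref{BE} has a Lorenz attractor for every small $\e$. The same holds for any prescribed hyperbolic attractor of a flow, up to orbit equivalence. In particular, the Boltzmann equation can have attractors of arbitrarily large dimension, with positive topological entropy and infinitely many periodic solutions.
\end{corollary}

The period $\ell$ depends on $X$ and $\eta$, and the attraction is local. Nothing is claimed for exactly uniform plates.

Section 2 constructs the invariant manifold for \eqref{OB}. Section 3 contains the linear kinetic estimates. In Section 4 we prove the convergence of the solution maps and Theorem \ref{main}.

\section{Hydrodynamic case}

Fix $\cM,X,\eta$. We say that a vector field $Z$ on an open subset of $\R^d$ \emph{realizes} $X$ if there is a $C^3$ embedding $j$ of $\cM$ whose image is invariant, attracting and $3$-normally hyperbolic, and $\|j^*Z-X\|_{C^1}<\eta$. We use two classical theorems.

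\smallskip
\noindent{\bf(A)} \cite{F1,HPS} A compact, attracting, $n$-normally hyperbolic invariant manifold of a flow or a diffeomorphism persists under $C^n$-small perturbations and depends continuously on them in $C^n$. It attracts a fixed neighborhood exponentially, with asymptotic phase and with uniform constants. In particular, realizing $X$ is an open property in $C^3$.

\smallskip
\noindent{\bf(B)} \cite{F2} Consider a smooth system $\dot y=Z_1(y,\xi)$, $\dot\xi=\Lambda Z_2(y,\xi)+Z_3(y,\xi)$. Assume that $Z_2$ vanishes on a smooth graph $\xi=\xi_*(y)$, on which the spectrum of $\partial_\xi Z_2$ has negative real part. For large $\Lambda$ the system has, over any compact set, an attracting slow manifold with reduced field $C^3$-close to $Z_1(y,\xi_*(y))$. So if the latter field realizes $X$, the full system does too.

\begin{lemma}\label{poly}
$X$ is realized by a field $By+\mathcal P(y)$ on some $\R^d$, with $B$ linear and $\mathcal P$ a homogeneous cubic polynomial.
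\end{lemma}

\pf{Lemma \ref{poly}} Embed $\cM$ in a Euclidean space, with nearest point projection $\varpi$. For large $\Lambda$ the field $X(\varpi y)-\Lambda(y-\varpi y)$ realizes $X$. By (A), so does a polynomial field $\sum_{|\alpha|\le n}c_\alpha y^\alpha$. For each multi-index $\alpha\ne0$ pick $i=i(\alpha)$ with $\alpha_i>0$, and consider
$$\dot y=\sum c_\alpha\xi_\alpha,\qquad\dot\xi_0=\Lambda(\xi_0-\xi_0^3),\qquad\dot\xi_\alpha=\Lambda(\xi_0y_i\xi_{\alpha-e_i}-\xi_\alpha).$$
On the graph $\xi_\alpha=y^\alpha$ the fast Jacobian is triangular, with eigenvalues $-2$ and $-1$. Now apply (B). \epf

We turn to \eqref{OB} with $\lambda=\lambda_c$. Put $\gamma^2=\hat\eta\hat\kappa Ra_c$, $\vartheta=-\lambda_cz+(\gamma/G)\theta$ and $U=(u,\theta)$. Modulo gradients in the first component, the equations become
$$\mathcal B\partial_tU=\cL U-N(U,U),$$
where $\mathcal BU=(u,\theta-\frac25\bar\theta)$, $\cL U=(\hat\eta\Delta u+\gamma\theta e_z,\ \hat\kappa\Delta\theta+\gamma u_z)$ and $N(U,U')=u\cdot\nabla U'$. We write $[U,U']=N(U,U')+N(U',U)$. The $L^2$ product $(\cdot,\cdot)$ is averaged in $x$. With homogeneous boundary conditions $\cL$ is symmetric, and $(U',N(U,U'))=0$ for real fields.

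Both $\cL$ and $N$ commute with horizontal rotations and reflections. They also commute with $(u_h,u_z,\theta)(z)\mapsto(u_h,-u_z,-\theta)(-z)$, where $u_h$ is the horizontal velocity. A field is of \emph{type $\pm$} if this map multiplies it by $\pm1$.

For a wave vector $q\neq0$ put $a=q\cdot q$ and write $U=(iqY'+q^\perp Z,\,aY,\,\Theta)e^{iq\cdot x}$. The equation $\cL U=(\mathsf f_h,\mathsf f_z,\mathsf f_\theta)e^{iq\cdot x}$ is then
\begin{equation}\label{ode}
\begin{gathered}
\hat\eta(\partial_z^2-a)^2Y-\gamma\Theta=-\mathsf f_z-\frac iaq\cdot\mathsf f_h',\qquad\hat\kappa(\partial_z^2-a)\Theta+\gamma aY=\mathsf f_\theta,\\
\hat\eta(\partial_z^2-a)Z=\frac1aq^\perp\cdot\mathsf f_h,\qquad Y=Y'=\Theta=Z=0\ \text{ on }\partial I.
\end{gathered}
\end{equation}
The operator on the left is invertible at $a=0$. By the analytic Fredholm theorem, $\cL^{-1}$ is therefore meromorphic in $q\in\C^2$. It is holomorphic where $a\notin\Sigma$, for a discrete set $\Sigma\subset\C$ containing $0$. For two fields with $Z=0$, a direct computation gives
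\begin{equation}\label{hor}
[U_1,U_2]_h=-i(q_1\cdot q_2)(q_1+q_2)Y_1'Y_2'+i\big(a_1Y_1Y_2''\,q_2+a_2Y_2Y_1''\,q_1\big).
\end{equation}

We recall the linear theory \cite{Yu}. For real $q\ne0$, the least value $Ra(|q|)$ of $\gamma^2/\hat\eta\hat\kappa$ for which the homogeneous problem \eqref{ode} has a nontrivial solution is a simple eigenvalue. The corresponding $Y,\Theta$ are even and positive. The function $Ra(\cdot)$ is analytic, tends to infinity at $0$ and $\infty$, and has minimum $Ra_c$. Call $q$ \emph{critical} if $Ra(|q|)=Ra_c$. The critical vectors form finitely many circles, and we let $k_c$ be the largest radius. The top eigenvalue $\mu(|q|)$ of $\cL$ at wave vector $q$ is negative unless $q$ is critical, in which case it is zero. For $|k|=k_c$ the normalized null vector is
$$\phi_k=(ikW_c'/k_c^2,\ W_c,\ \Theta_c)e^{ik\cdot x}.$$
All null vectors are of type $-$, so $\cL$ is invertible on type $+$ fields for every real $q$.

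We shall need that $W_c''(\frac12)\ne0$. Otherwise $W_c''-k_c^2W_c$ would vanish on $\partial I$, and it would be negative inside by \eqref{ode} and the maximum principle. But its integral against $\cosh k_cz$ is zero.

Let $\psi_q=(iqY_a',aY_a,\Theta_a)e^{iq\cdot x}$ be the type $+$ solution of $\cL\psi_q=0$ with $Y_a=Y'_a=0$ and $\Theta_a=\pm1$ at $z=\mp\frac12$. It is analytic for all real $q$, and holomorphic for $a\notin\Sigma$. At $a=0$,
\begin{equation}\label{a0}
\Theta_0=-2z,\qquad Y_0=-\frac{\gamma}{60\hat\eta}z(z^2-\tfrac14)^2,\qquad\text{so that }Y_0''(\tfrac12)\neq0 .
\end{equation}

\begin{lemma}\label{latt}
Given $n_0$ and an arc of the circle $|k|=k_c$, there are a set $\cK_0$ of $n_0$ points in the arc, a finite set $\cK\supset\pm\cK_0$ on the circle, and square lattices of arbitrarily small mesh whose set of critical vectors is exactly $\cK$.
\end{lemma}

\pf{Lemma \ref{latt}} Consider the ratios $k^2/k_c^2<1$, where $k$ runs over the other critical radii. We use only primes that do not divide the denominator of any rational one among these ratios. Take a prime $\mathsf p\equiv1\bmod4$ and write $\mathsf p=\mathsf z\bar{\mathsf z}$ in $\Z[i]$. The powers of $\mathsf z/\bar{\mathsf z}$ are dense in the unit circle. So for some $n$ we can choose $\cK_0$ in the lattice $k_c\mathsf p^{-n}\Z[i]$. Let $\cK$ be the intersection of this lattice with the circle.

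Now divide the lattice by a large prime $\mathsf p'\equiv3\bmod4$. A Gaussian integer whose norm is divisible by $\mathsf p'$ is itself divisible by $\mathsf p'$, so no new point appears on the circle. A point on another critical circle would make $(k^2/k_c^2)\mathsf p^{2n}\mathsf p'^2$ an integer, which is impossible. \epf

Take one of these lattices as the dual lattice of the torus. Then $E=\ker\cL$ consists of the fields $\phi=\sum_{k\in\cK}A_k\phi_k$ with $A_{-k}=\bar A_k$. Let $\Pi$ be the orthogonal projection on $E$. We choose
\begin{equation}\label{bb}
b=\frac\gamma G\Big(\delta\sum_{q\in\mathcal Q}\beta_qe^{iq\cdot x}+\delta^2\beta_0\Big),\qquad\beta_{-q}=\beta_q\in\R,\quad\beta_0\in\R,
\end{equation}
where $\mathcal Q=-\mathcal Q$ is a finite subset of the lattice, disjoint from $\cK-\cK$. Put $\psi=\sum_{\mathcal Q}\beta_q\psi_q$.

Let $H$ be the space of $U\in L^2_zH^2_x$ with $\operatorname{div}u=0$ and $u_z=0$ on the plates. Let $\mathcal V\subset H$ consist of those $U$ with $\nabla U\in L^2_zH^2_x$ that vanish on the plates. After subtracting $\delta\psi+\delta^2\beta_0\psi_0$ from $U$ we have a semilinear parabolic equation in $H$ in the sense of \cite{He}. Indeed, $\mathcal A=1-\mathcal B^{-1}\cL$ is positive and self-adjoint for the product weighted by $\mathcal B$, and has compact resolvent. Stokes regularity and interpolation give $D(\mathcal A^{7/8})\subset W^{1,\infty}_zH^2_x$, so $N$ maps $H\times H$ into $D(\mathcal A^{-7/8})$. The solution map is analytic in the datum and in $b$. For $t>0$ it takes values in $\mathcal V\subset L^\infty_zH^2_x$.

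The center manifold theorem \cite[Ch.~6]{He}, with $\delta$ as an extra variable, gives a locally invariant graph over $E$ of any prescribed finite smoothness. Put $U_1=\phi+\delta\psi$. The quadratic part $-\Pi N(U_1,U_1)$ of the reduced field vanishes, because $N(\phi,\phi)$ and $N(\psi,\psi)$ are of type $+$ and $\mathcal Q\cap(\cK-\cK)=\emptyset$. Hence the second order part of $U$ is $U_2=\cL^{-1}N(U_1,U_1)+\delta^2\beta_0\psi_0$, and the cubic part of the reduced field is $-\Pi[U_1,U_2]$. Only terms of type $-$ survive the projection. Therefore, after rescaling $\phi$ by $\delta$ and time by $\delta^{-2}$, the reduced field converges in $C^3_{loc}$, as $\delta\to0$, to
\begin{equation}\label{amp}
\sB\phi+\mathcal C(\phi),\qquad\mathcal C(\phi)=-\Pi[\phi,\cL^{-1}N(\phi,\phi)],
\end{equation}
$$\sB\phi=-\Pi\Big([\psi,\cL^{-1}[\psi,\phi]]+[\phi,\cL^{-1}N(\psi,\psi)]+\beta_0[\phi,\psi_0]\Big).$$

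\begin{lemma}\label{cubic}
The $k$-th amplitude of $\mathcal C(\phi)$ is $-A_k\sum_{k'\in\cK/\pm}g(k,k')|A_{k'}|^2$. The coefficient $g$ depends only on the angle between $k$ and $k'$. Moreover $g(k,k)=g_0>0$, and $g(k,k')\to2g_0$ as $k'\to k$ with $k'\ne k$.
\end{lemma}

\pf{Lemma \ref{cubic}} A nonzero vector is the sum of two points of the circle in at most one way. Hence three such points with sum $k$ are of the form $k,k',-k'$. For $k'\ne\pm k$ the coefficient $g(k,k')$ equals
$$\tilde g(k,k')=\big(\phi_k,\ [\phi_k,\cL^{-1}[\phi_{k'},\phi_{-k'}]]+[\phi_{k'},\cL^{-1}[\phi_k,\phi_{-k'}]]+[\phi_{-k'},\cL^{-1}[\phi_k,\phi_{k'}]]\big).$$
For $k'=k$ the triple has three orderings instead of six, so $g_0=\frac12\tilde g(k,k)$.

By \eqref{hor}, the horizontal part of $[\phi_k,\phi_{-k'}]$ is $q=k-k'$ times a smooth scalar. The right-hand sides in \eqref{ode} are then regular at $q=0$, and the solution tends to that of the problem with $q=0$. Thus $\tilde g$ is continuous at $k'=k$.

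Finally let $\phi=\phi_k+\phi_{-k}$ and $V=\cL^{-1}N(\phi,\phi)$. Then
$$-2g_0=(\phi,\mathcal C(\phi))=(N(\phi,\phi),V)=(\cL V,V).$$
This is negative, since $V$ is of type $+$ and the temperature component of $N(\phi,\phi)$ has horizontal mean $2(W_c\Theta_c)'\not\equiv0$. \epf

We now study $\sB$. For $q_1+q_2=k-k'$ define
\begin{equation}\label{mdef}
\begin{aligned}
\sm(k,k';q_1)=-\big(\phi_k,\ &[\psi_{q_2},\cL^{-1}[\psi_{q_1},\phi_{k'}]]+[\psi_{q_1},\cL^{-1}[\psi_{q_2},\phi_{k'}]]\\
&+[\phi_{k'},\cL^{-1}[\psi_{q_1},\psi_{q_2}]]\big).
\end{aligned}
\end{equation}
This is continuous in $q_1$ as long as $k'+q_1$ and $k'+q_2$ are not critical. It is real, because all operations preserve fields with imaginary horizontal components and real remaining components. Also $\sm(-k,-k';-q_1)=\sm(k,k';q_1)$. With $c_0=2\int W_c\Theta_c>0$, the matrix of $\sB$ is
\begin{equation}\label{Bkk}
\sB_{kk'}=c_0\beta_0\delta_{kk'}+\frac12\sum_{q_1+q_2=k-k'}\beta_{q_1}\beta_{q_2}\sm(k,k';q_1).
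\end{equation}

\begin{lemma}\label{pole}
Let $k,k'\in\cK$.

\noindent{\rm(a)} If $k'\ne k$, the vector $(\sm(k,k';q),\sm(k',k;-q))$ is, for suitable $q$, nonzero and as nearly parallel to $(1,1)$ as we wish.

\noindent{\rm(b)} For suitable $q$, a positive multiple of the diagonal matrix $(\sm(k_1,k_1;q))_{k_1\in\cK}$ is as close as we wish to the projection on the modes $\pm k$.
\end{lemma}

\pf{Lemma \ref{pole}} The number $c(k,k')=-(\phi_k,[\psi_{k-k'},\phi_{k'}])$ is an even analytic function of the angle between $k$ and $k'$, and $c(k,k)=c_0$. So it vanishes for only finitely many angles. Let $|k''|=k_c$, and let $k'+q_1\to k''$ through noncritical vectors. Splitting off the top eigenvector of $\cL$, we see that the first term in \eqref{mdef} equals
\begin{equation}\label{res}
\frac{c(k,k'')c(k'',k')+o(1)}{|\mu(|k'+q_1|)|},\qquad\mu\to0 .
\end{equation}
For all but finitely many $k''$ the numerator has a nonzero limit. The third term in \eqref{mdef} stays bounded, since there $\cL^{-1}$ acts on a field of type $+$.

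If $k'\ne-k$, the second term also stays bounded, provided that $k+k'-k''$ is not critical. This excludes only finitely many $k''$. In $\sm(k',k;-q_1)$ the intermediate vector $k-q_2$ equals $k'+q_1$, and it produces the same singularity \eqref{res}. If $k'=-k$, the two components of the vector in (a) are equal. In that case $k'+q_2=-(k'+q_1)$, and the second term doubles the singularity. This proves (a).

For (b) take $k'=k$, so that the numerator in \eqref{res} tends to $c(k,k'')^2>0$. For $k_1\ne\pm k$ the entries stay bounded, because $k_1\pm(k''-k)$ is noncritical for all but finitely many $k''$. \epf

The next lemma provides the antisymmetric part of $\sB$.

\begin{lemma}\label{chiral}
Let $|k|=|k'|=k_c$. Unless the angle between $k$ and $k'$ belongs to a fixed finite set, there is $q_1\in\R^2$ with $\sm(k,k';q_1)\ne\sm(k',k;-q_1)$.
\end{lemma}

\pf{Lemma \ref{chiral}} Choose coordinates in which
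$$k=(\alpha,s),\quad k'=(\alpha,-s),\quad q_1=(\xi,s+\zeta),\quad q_2=(-\xi,s-\zeta),$$
with $\alpha=k_c\cos\omega$ and $s=k_c\sin\omega$. Let $D(\omega,\xi,\zeta)=\sm(k,k';q_1)-\sm(k',k;-q_1)$. A rotation by $\pi$ followed by the reflection $x_2\mapsto-x_2$ shows that $\sm(k',k;-q_1)$ is obtained from $\sm(k,k';q_1)$ by changing $\xi$ into $-\xi$.

Replace $\bar\phi_k$ by $\phi_{-k}$ in the scalar product. Then $D$ extends meromorphically to $\C^3$. The contribution $D_1$ of the first two terms in \eqref{mdef} is holomorphic wherever
\begin{equation}\label{reg}
a_1=q_1\cdot q_1,\qquad a_2=q_2\cdot q_2,\qquad(\alpha\pm\xi)^2+\zeta^2\qquad\text{lie outside }\Sigma .
\end{equation}

In the third term, $V=\cL^{-1}[\psi_{q_1},\psi_{q_2}]$ has wave vector $(0,2s)$. The change $\xi\mapsto-\xi$ reverses its first velocity component, which we write as $ih(z)e^{2isx_2}$, and leaves the rest of $V$ unchanged. By \eqref{ode} and \eqref{hor}, $h$ vanishes on $\partial I$ and
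$$\hat\eta(h''-4s^2h)=\xi\,\mathsf F,\qquad\mathsf F=a_2Y_{a_2}Y_{a_1}''-a_1Y_{a_1}Y_{a_2}'' .$$
Let $V_1=(ih,0,0,0)e^{2isx_2}$. Then
$$N(V_1,\phi_{k'})=-\alpha h\,e^{2isx_2}\phi_{k'},\qquad N(\phi_{k'},V_1)=i\Big(\frac{2s^2}{k_c^2}W_c'h+W_ch'\Big)e^{ik\cdot x}(1,0,0,0).$$
Pairing with $\phi_k$ and integrating by parts once, we get
$$D=D_1+2\alpha\int_Ih\,\mathsf H\,dz,\qquad\mathsf H=\frac{k_c^2-4s^2}{k_c^4}W_c'^2+W_c^2+\Theta_c^2+\frac{(W_c^2)''}{2k_c^2}.$$
The function $\mathsf F$ is even. So, with $e_n=\cos n\pi z$,
$$h=-\frac{2\xi}{\hat\eta}\sum_{n\ \mathrm{odd}}\frac{e_n\int\mathsf Fe_n}{n^2\pi^2+4s^2}.$$
Consequently $D-D_1$ has a pole at $s=in\pi/2$ if $\alpha\xi\int\mathsf Fe_n\int\mathsf He_n\ne0$ there.

For a smooth even function $\varphi$ with $\varphi(\frac12)=0$, integration by parts gives
$$\Big|\int_I\varphi e_n\Big|=\frac{2|\varphi''(\frac12)|}{(n\pi)^3}+O(n^{-5}).$$
At $s=in\pi/2$, the function $\mathsf H$ is the sum of $n^2\pi^2k_c^{-4}W_c'^2$ and a fixed function of this kind. Hence $|\int\mathsf He_n|=4W_c''(\frac12)^2/(k_c^4n\pi)+O(n^{-3})$, which is nonzero for large $n$.

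Next fix small positive numbers $a_1\ne a_2$. Then $\mathsf F(\frac12)=0$, and
$$\mathsf F''(\tfrac12)=(a_2-a_1)Y_{a_1}''(\tfrac12)Y_{a_2}''(\tfrac12)\ne0$$
by \eqref{a0}. So $\int\mathsf Fe_n\ne0$ for large odd $n$. These values of $a_1,a_2$ are attained at $\zeta=(a_1-a_2)/4s$ and $\xi^2=a_1-(s+\zeta)^2$. For large $n$ we have $\xi\ne0$, and $\alpha^2=k_c^2+n^2\pi^2/4\ne0$. After a small change of $(\xi,\zeta)$ the product is still nonzero and \eqref{reg} holds. Thus $D$ is unbounded near that point, and $D\not\equiv0$.

It follows that $D(\omega_0,\xi_0,\zeta_0)\ne0$ at some real point where \eqref{reg} holds and $4s^2\notin\Sigma$. The function $D(\cdot,\xi_0,\zeta_0)$ is meromorphic on $\C$, periodic, and not identically zero. So only finitely many real $\omega$ modulo $2\pi$ are zeros of it or violate these conditions. \epf

\begin{lemma}\label{control}
Suppose that no angle between vectors $k\ne\pm k'$ of $\pm\cK_0$ lies in the finite set of Lemma \ref{chiral}. Let $\sB^*$ be a real matrix indexed by $\cK$, with $\sB^*_{-k,-k'}=\sB^*_{kk'}$, whose off-diagonal entries vanish unless $k,k'\in\pm\cK_0$. Then the lattice in Lemma \ref{latt} and the data in \eqref{bb} can be chosen so that $\sB$ is as close to $\sB^*$ as we wish.
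\end{lemma}

\pf{Lemma \ref{control}} We build $\mathcal Q$ from two kinds of groups. A group $\{\pm q\}$ contributes to \eqref{Bkk} the diagonal matrix $\beta_q^2\sm(k_1,k_1;q)$. A group $\{\pm q_1,\pm q_2\}$ with $q_1+q_2=k-k'\ne0$ contributes a diagonal matrix, and adds
$$\beta_{q_1}\beta_{q_2}\big(\sm(k,k';q_1),\,\sm(k',k;-q_1)\big)$$
to $(\sB_{kk'},\sB_{k'k})$ and to $(\sB_{-k,-k'},\sB_{-k',-k})$. No other entry is affected, because $(-k',-k)$ is the only other pair on the circle with difference $k-k'$. Each group has one free vector in $\R^2$. Its contribution is continuous in that vector outside finitely many circles, which we avoid.

For $k\ne\pm k'$ in $\pm\cK_0$, Lemmas \ref{pole}(a) and \ref{chiral} give two linearly independent vectors of the displayed form. For $k'=-k$ there is only one entry to prescribe, and Lemma \ref{pole}(a) suffices. The products $\beta_{q_1}\beta_{q_2}$ are arbitrary real numbers. So the sum of the contributions of finitely many groups has the off-diagonal entries of $\sB^*$. Now take $\beta_0$ so negative that the remaining diagonal discrepancy is positive. By Lemma \ref{pole}(b) we can approximate this discrepancy with groups of the first kind.

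The matrix $\sB$ equals the sum of these contributions if no element of $\mathcal Q$, and no further sum of two elements, lies in $\cK-\cK$. Each such element or sum is a nonconstant affine function of the free vectors. So the condition holds on an open dense set. We move the free vectors slightly into this set, and then into a sufficiently fine lattice from Lemma \ref{latt}. \epf

\begin{theorem}\label{fluid}
There are $\ell$ and data in \eqref{bb} such that \eqref{amp} realizes $X$. Consequently, for small $\delta$, the reduced field of \eqref{OB} on the center manifold, divided by $\delta^2$, realizes $X$ on an invariant manifold $\cM_0$ at distance $O(\delta)$ from the conduction state.
\end{theorem}

\pf{Theorem \ref{fluid}} Take $B,\mathcal P,d$ from Lemma \ref{poly}. Cubes of linear forms span the cubic forms on $\R^d$. Using both $l$ and $2l$, we find linear forms $l_1,\dots,l_{n_0}$ such that the pairs $(l_j,l_j^3)$ span the space of all pairs (linear form, cubic form). The pairs $(l_j,\ g_0l_j^3-2g_0l_j\sum_il_i^2)$ are their images under an invertible linear map, so they span this space too.

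Choose $\cK_0=\{k_1,\dots,k_{n_0}\}$ in a very short arc. Then the hypothesis of Lemma \ref{control} holds. By Lemma \ref{cubic}, the pairs $(l_j,p_j)$ with $p_j=-l_j\sum_ig(k_j,k_i)l_i^2$ still span. So there are numbers $\mathcal W_{ij}$ with
$$\sum_j\mathcal W_{ij}(l_j,p_j)=(y_i,\mathcal P_i),\qquad i=1,\dots,d.$$
Define $\mathcal Uy=\sum_jl_j(y)(\phi_{k_j}+\phi_{-k_j})$ and $(\mathcal W\phi)_i=\sum_j\mathcal W_{ij}\operatorname{Re}A_{k_j}$. Then $\mathcal{WU}=1$ and $\mathcal W\mathcal C(\mathcal Uy)=\mathcal P(y)$. Put
$$\sB^*=\mathcal UB\mathcal W-\Lambda(1-\mathcal{UW}).$$
In the variables $y=\mathcal W\phi$ and $\xi=(1-\mathcal{UW})\phi$, the field $\sB^*+\mathcal C$ has the form in (B), with $\xi_*=0$ and slow field $By+\mathcal P(y)$. So it realizes $X$ for large $\Lambda$. Lemma \ref{control} applies to $\sB^*$, and $\mathcal C$ does not change when the lattice is refined. Both assertions now follow from (A). \epf

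\section{Kinetic case: the linear problem}

In this section $\ell,G,\lambda$ and a smooth function $b$ are fixed arbitrarily. Constants do not depend on $\e$, which is small, and functions may be complex valued. We work on a time interval $[0,\bar t\,]$ with $\bar t\le1$.

Let $Lf=-2M^{-1/2}Q(M,\sqrt Mf)$ and $\Gamma(f,f')=M^{-1/2}Q(\sqrt Mf,\sqrt Mf')$. Let $\nu\sim1+|v|$ be the collision frequency, $P$ the projection on $\ker L$, and $f^\perp=f-Pf$. The norm $\|\cdot\|_\infty$ now includes the supremum in $t$. The norm $\|\cdot\|_{2,2}$ is the $L^2_{t,z,v}$-norm of $|f|$, and
$$\|f\|_4^4=\int\Big(\int\nu|f|^2dv\Big)^2dzdt .$$
On the plates, $\|\cdot\|_\sim$ is the $L^2(|v_z|dvdt)$-norm of $|f|$, over incoming or outgoing velocities as appropriate.

We use the following standard facts for hard spheres \cite{CIP,Gl}. First, $P\Gamma=0$, and $L$ is bounded and coercive for the norm $\|\nu^{1/2}f^\perp\|_{L^2_v}$. Second, the gain and loss parts of $L-\nu$ are dominated by an integral operator $K$ with kernel $\mathsf k\ge0$, where $\sup_v\int\mathsf k(v,v')^2dv'<\infty$ and $K(1/w)\le C/(\nu w)$. Third, the gain and loss parts of $\Gamma$ satisfy
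\begin{equation}\label{Gam}
\|\nu^{-1/2}\Gamma(f,f')\|_{2,2}\le C\|f\|_4\|f'\|_4,\qquad\|\Gamma(f,f')/\nu\|_\infty\le C\|f\|_\infty\|f'\|_\infty .
\end{equation}
Here we use that $H^2_x$ is an algebra. For every $\eta_1>0$,
\begin{equation}\label{Kb}
wK|f|\le\eta_1\|f\|_\infty+C_{\eta_1}\int|f|dv .
\end{equation}
For large $v$ this follows from the bound on $K(1/w)$. For bounded $v$ it follows from $(K|f|)^2\le C\int|f|^2dv\le C\|f\|_\infty\int|f|dv$.

Let $Jf=\int_{\rm out}|v_z|\sqrt Mf\,dv$ be the flux at the plates, and $P_\gamma f=\sqrt{2\pi M}\,Jf$. The linear problem is
\begin{equation}\label{lin}
\begin{aligned}
&\partial_tf+\frac1\e v\cdot\nabla f-G\partial_{v_z}f+\frac G2v_zf+\frac{\rho_\e}{\e^2}Lf=\frac1\e g+s,\\
&f|_{\rm in}=P_\gamma f+\e r,\qquad f(0)=f_0\in\cX ,
\end{aligned}
\end{equation}
with $Pg=0$, $\int\sqrt Ms\,dv=0$ and $\int_{\rm in}|v_z|\sqrt Mr\,dv=0$. These conditions keep the total mass of $f$ equal to zero. We measure the data by
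\begin{align*}
\cD_2&=\|f_0\|_2+\|\nu^{-1/2}g\|_{2,2}+\|s\|_{2,2}+\e^{1/2}\|r\|_\sim,\\
\cD&=\|f_0\|_{(\e)}+\|\nu^{-1/2}g\|_{2,2}+\e^{3/2}\|g/\nu\|_\infty+\|s\|_\infty+\e^{1/4}\|r\|_\sim+\e^{3/4}\|r\|_\infty .
\end{align*}
Note that $\cD_2\le C\cD$. If $\cD<\infty$, there is a unique mild solution with $\|f\|_\infty<\infty$. Indeed, for fixed $\e$ the integral equations for $f$ and $Jf$ form a contraction on short time intervals, because the velocities that travel from a plate to a plate in a short time have small Gaussian measure.

Extend $f$ to $z\in\R/2\Z$ by the reflection $(z,v_z)\mapsto(1-z,-v_z)$, and by zero for $t\notin[0,\bar t\,]$. Let $(\sigma,k,\xi)$ be dual to $(t,x,z)$, and put $\zeta=(\e\sigma,k,\xi)$.

\begin{lemma}\label{l2}
The solution of \eqref{lin} satisfies
\begin{gather}
\sup_t\|f\|_2+\e^{-1}\|\nu^{1/2}f^\perp\|_{2,2}+\e^{-1/2}\|(1-P_\gamma)f\|_\sim+\|P_\gamma f\|_\sim\le C\cD_2,\label{en}\\
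\big\|\min(|\zeta|,\e^{-1})\widehat{Pf}\big\|\le C\cD_2,\label{mac}
\end{gather}
where the last norm corresponds to $\|\cdot\|_{2,2}$ by Plancherel's identity.
\end{lemma}

\pf{Lemma \ref{l2}} Take the $H^2_x$ product of \eqref{lin} with $f/\rho_\e$ and integrate. The term $Gv_zf/2$ cancels against the derivative of $1/\rho_\e$. Since $r$ is orthogonal to $\sqrt M$, the outgoing minus the incoming boundary term is $\|(1-P_\gamma)f\|_\sim^2-\e^2\|r\|_\sim^2$ on each plate, up to a positive constant factor. Coercivity and $Pg=0$ then give the first three bounds in \eqref{en}. They also show that $\int|f|^2/\rho_\e$ is nonincreasing while $g,s,r$ vanish. It follows that
\begin{equation}\label{tr}
\e\partial_tf+v\cdot\nabla f-\e G\partial_{v_z}f=h,\qquad\|\nu^{-1/2}h\|_{2,2}\le C\cD_2 .
\end{equation}
Multiply \eqref{tr} by $zv_z\varphi(v)f$, with $0\le\varphi\in C_c^\infty$. This bounds $\int v_z^2\varphi|f|^2dvdt$ on both plates by $C\cD_2^2$, and hence bounds $P_\gamma f$.

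The extended function satisfies \eqref{tr}, with $G$ replaced by $-G$ in the reflected slab, and with two additional sources. The first is $\e(f_0\delta_{t=0}-f(\bar t)\delta_{t=\bar t})$. The second is carried by the plates, with density $\pm v_z(f(v_z)-f(-v_z))$. The part $P_\gamma f$ cancels in this difference, so the density is $O(\e^{1/2}\cD_2)$ in $L^2$ after integration against Schwartz functions of $v$.

Take the Fourier transform and project on $\sqrt M$ times the polynomials of degree at most $3$. This space contains $(\e\sigma+(k,\xi)\cdot v)\widehat{Pf}$. The norm of that function is at least $c|\zeta|\|\widehat{Pf}\|_{L^2_v}$, by homogeneity and compactness. Thus
$$|\zeta|\|\widehat{Pf}\|_{L^2_v}\le C|\zeta|\|\hat f^\perp\|_{L^2_v}+h_1(\sigma,k,\xi)+\e h_2(k,\xi)+\e^{1/2}h_3(\sigma,k),$$
where each $h_i$ has norm at most $C\cD_2$ in its own variables. Multiply by $\min(1,1/\e|\zeta|)$, square and sum. The bounds
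$$\int\min(1,(\e^2\sigma)^{-2})d\sigma\le C\e^{-2},\qquad\sum_\xi\min(1,(\e\xi)^{-2})\le C\e^{-1}$$
give \eqref{mac}. \epf

\begin{lemma}\label{linf}
We have $\|f\|_\infty\le C\e^{-2/3}\cD$ and $\|tf\|_\infty\le C\e^{-1/2}\cD$.
\end{lemma}

\pf{Lemma \ref{linf}} Put
$$\mathsf A=\|f_0\|_\infty+\e\|g/\nu\|_\infty+\e^2\|s\|_\infty+\e\|r\|_\infty,\qquad\mathsf J=\sup|Jf|,\qquad\mathsf N=\sup_t\|f\|_2 .$$
At time $t-\e^2\tau$, the backward characteristic from $(t,z,v)$ has height $Z=z-\e\tau v_z-\e^3G\tau^2/2$ and velocity $V=v+\e^2G\tau e_z$. Let $\tau_*$ be the value of $\tau$ at which it reaches a plate or the time $0$. Since $|V|^2+2\e GZ$ is constant, the values of $w,\nu,M$ at $V$ are comparable with those at $v$. The horizontal motion is an isometry of $H^2_x$. Therefore
\begin{equation}\label{mild}
|f|(t,z,v)\le\frac{C\mathsf A}w+C\mathsf J\sqrt Me^{-c\tau_*}\mathbf 1_{\rm plate}+C\int_0^{\tau_*}e^{-c\tau}K|f|(t-\e^2\tau,Z,V)d\tau .
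\end{equation}
By \eqref{Kb} and $\mathsf J\le C\sup\int|f|dv$, this gives
\begin{equation}\label{step}
\|f\|_\infty\le C\Big(\mathsf A+\sup_{t,z}\int|f|dv\Big).
\end{equation}

Now integrate the last term of \eqref{mild} in $v$. The region $|v|>R$ contributes at most $\eta_1\|f\|_\infty$ if $R$ is large. For $|v|\le R$ we use $K|f|\le C(\int|f|^2dv')^{1/2}$, the Cauchy--Schwarz inequality and the change of variable $v_z\mapsto Z$. The result is at most $C_R\mathsf N\int e^{-c\tau}(\e\tau)^{-1/2}d\tau$. Hence
$$\sup\int|f|dv\le C(\mathsf A+\mathsf J)+\eta_1\|f\|_\infty+C_{\eta_1}\e^{-1/2}\mathsf N .$$
On a plate, integrate \eqref{mild} over outgoing velocities only. For each of these, the value of $\tau$ needed to reach a plate tends to infinity as $\e\to0$. So the second term of \eqref{mild} contributes $o(1)\mathsf J$, and
$$\mathsf J\le C\mathsf A+\eta_1\|f\|_\infty+C_{\eta_1}\e^{-1/2}\mathsf N .$$
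Inserting the last two inequalities in \eqref{step}, with $\eta_1$ small, gives $\|f\|_\infty\le C(\mathsf A+\e^{-1/2}\mathsf N)$. Together with \eqref{en} this is the first claim.

The argument did not use the orthogonality conditions on the data. So we may apply it to $tf$, which has zero initial value and $s$ replaced by $ts+f$. For these data $\mathsf A\le C\e^{-1/2}\cD$, and the second claim follows. \epf

Let $f_1=(1-\e^2\partial_z^2)^{-1}Pf$ on $\R/2\Z$. This operator is convolution with a probability density. So Lemmas \ref{l2} and \ref{linf} give
$$\sup_t\|f_1\|_2+\|\partial_zf_1\|_{2,2}+\e^{-1}\|\nu^{1/2}(f-f_1)\|_{2,2}+\e^{2/3}\|f-f_1\|_\infty\le C\cD .$$
In particular $\|f-f_1\|_4\le C\e^{1/6}\cD$. For functions with values in $\ker L$ we have the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|\varphi\|_4^4\le C\sup_t\|\varphi\|_2^2\ \|\varphi\|_{2,2}\big(\|\varphi\|_{2,2}+\|\partial_z\varphi\|_{2,2}\big).
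\end{equation}
Applying it to $f_1$, we obtain on any time interval of length $\tau$
\begin{equation}\label{L4}
\|f\|_4\le C(\tau^{1/8}+\e^{1/6})\cD .
\end{equation}

We now identify the limit. From here on $U=(u,\theta)\in H$ stands for $(u,\vartheta-\vartheta_w)$. Put
$$\iota U=\Big(u\cdot v+\theta\frac{|v|^2-5}2+\bar\theta\Big)\sqrt M .$$
We give $H$ the equivalent norm $\|\iota U\|_2$. Then $\iota$ is an isometry, and its adjoint satisfies $\iota^*\iota=1$. Let $\langle\cdot,\cdot\rangle$ be the bilinear $L^2(\Omega\times\R^3)$ product. For $U,U'\in\mathcal V$, the function $v\cdot\nabla\iota U'$ is orthogonal to $\ker L$, and
\begin{gather*}
\langle\iota U,\iota U'\rangle=\int u\cdot u'+\tfrac52(\theta-\tfrac25\bar\theta)\theta',\\
\langle L^{-1}v\cdot\nabla\iota U,\,v\cdot\nabla\iota U'\rangle=\int\hat\eta\nabla u:\nabla u'+\tfrac52\hat\kappa\nabla\theta\cdot\nabla\theta' .
\end{gather*}
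The second identity defines $\hat\eta$ and $\hat\kappa$ \cite{BGL}. The limit of \eqref{lin} is the following problem: $U(0)=\iota^*f_0$ and, for all $U'\in\mathcal V$,
\begin{equation}\label{lim}
\frac d{dt}\langle\iota U,\iota U'\rangle+\langle L^{-1}(v\cdot\nabla\iota U-g),\,v\cdot\nabla\iota U'\rangle+G\int(u_z\theta'-\theta u_z')=\langle s,\iota U'\rangle .
\end{equation}
This is a linear parabolic problem in which the $G$-term is skew. It has a unique solution in $C_tH\cap L^2_t\mathcal V$, with norm at most $C\cD_2$. By \eqref{GN}, $\|\iota U\|_4\le C\bar t^{1/8}\cD_2$.

\begin{lemma}\label{lconv}
As $\e\to0$, uniformly in the data,
$$\|f-\iota U\|_{2,2}\le o(1)\cD_2,\qquad\|f-\iota U\|_4\le o(1)\cD .$$
For fixed $\tau>0$, uniformly in $t\in[\tau,\bar t\,]$,
\begin{equation}\label{pt}
\|f(t)-\iota U(t)\|_2\le o(1)\cD_2+C\cD_2(t-\tau,t),
\end{equation}
where $\cD_2(t-\tau,t)$ is the part of $\cD_2$ due to $g,s,r$ on $(t-\tau,t)$.
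\end{lemma}

\pf{Lemma \ref{lconv}} The second bound follows from the first by applying \eqref{GN} to $f_1-\iota U$. Both problems decouple in the horizontal wave vector, and $\cD_2$ is equivalent to a Hilbert norm. So for the first bound it suffices to consider $\e_n\to0$ and data with a single wave vector $k_n$ and $\cD_2\le1$, and to show that $f_n-\iota U_n\to0$ along a subsequence. If $|k_n|\to\infty$, both terms tend to zero, by Lemma \ref{l2} and the bound on $\nabla U_n$. So let $k_n=k$ be fixed, and let the data converge weakly. By the Aubin--Lions lemma, $U_n$ converges strongly in $L^2$ to the solution $U$ for the limit data.

We use twice the following observation.

\smallskip
\noindent$(*)$ Let $\varphi_n(z,v)$ be bounded in $L^2$, with $\varphi_n^\perp\to0$ and with $(1-P_\gamma)\varphi_n\to0$ on the outgoing boundary. Assume that $\int v_z\chi\varphi_ndv$ is bounded in $H^1(I)$ for each $\chi\in C_c^\infty(\R^3)$. Then a subsequence converges strongly to $(\rho+u\cdot v+\theta\frac{|v|^2-3}2)\sqrt M$, where $\rho,u,\theta\in H^1$ and $u=\theta=0$ on both plates.

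\smallskip
\noindent Indeed, finitely many of these moments determine an element of $\ker L$, and they converge uniformly along a subsequence. For the boundary values, take $\chi$ supported in the outgoing half space with $\int v_z\chi\sqrt Mdv=0$. This shows that on that half space the trace of the limit is a multiple of $\sqrt M$.

For smooth $U'\in\mathcal V$ supported away from the plates, \eqref{lin} and the zero mass condition give
\begin{equation}\label{weak}
\frac d{dt}\langle f,\iota U'\rangle=\langle\e^{-1}f^\perp,v\cdot\nabla\iota U'\rangle-G\langle f,(u_z'+\theta'v_z)\sqrt M\rangle+\langle s,\iota U'\rangle .
\end{equation}
Such $U'$ are dense in $\mathcal V$.

\emph{The weak limit.} Along a subsequence, $f_n\rightharpoonup f=Pf$ and $\e_n^{-1}f_n^\perp\rightharpoonup f^1$. Multiplying \eqref{lin} by $\e$ gives $v\cdot\nabla f+Lf^1=g$. Hence $P(v\cdot\nabla f)=0$, that is, $\operatorname{div}u=0$ and $\nabla(\rho+\theta)=0$. By \eqref{mac}, $f$ is in $L^2_tH^1_z$. By \eqref{tr}, $(*)$ applies to smooth time averages of $f_n$, so $u=\theta=0$ on the plates. Since the mass is zero, $f=\iota\tilde U$ with $\tilde U\in L^2_t\mathcal V$. Passing to the limit in \eqref{weak} shows that $\tilde U$ solves \eqref{lim}. Thus $f=\iota U$.

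\emph{Compactness.} By \eqref{mac}, the part of $Pf_n$ with $|\xi|>R$ or $\e|\sigma|>R$ has norm $O(R^{-1}+\e)$. It remains to treat large $|\sigma|\le R/\e$. Let the hat now denote the transform in $t$ only, and put
$$d(\sigma)=\e^{-1}\|\nu^{1/2}\hat f^\perp\|_2+\|\nu^{-1/2}\hat g\|_2+\|\hat s\|_2+\e^{-1/2}\|(1-P_\gamma)\hat f\|_{L^2(|v_z|dv)} .$$
Then $\int d^2d\sigma\le C$. We claim that for all $\eta_1,R>0$ there is $n_1$ such that every solution with wave vector $k$ and $\cD_2\le1$ satisfies
\begin{equation}\label{freq}
\|\hat f(\sigma)\|_2\le\eta_1d(\sigma)+\frac{n_1}{|\sigma|}\qquad\text{for }\e\le\frac1{n_1},\quad n_1\le|\sigma|\le\frac R\e .
\end{equation}
Given this, the part with $n_2\le|\sigma|\le R/\e$ has norm at most $C(\eta_1+n_1n_2^{-1/2})$ for $n_2\ge n_1$. So the frequency tails are uniformly small, and $f_n$ is relatively compact in $L^2$. This proves the first bound.

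Suppose that \eqref{freq} fails for $n_1=1,2,\dots$, at frequencies $\sigma_{n_1}$. Normalize $\hat f(\sigma_{n_1})$ to have norm one. After this normalization $d\le1/\eta_1$. The source $f_0-e^{-i\sigma\bar t}f(\bar t)$, which comes from the end points in time, has norm at most $C|\sigma_{n_1}|/n_1$. In the transform of \eqref{tr} this source is multiplied by $\e$, so it tends to zero. We may assume that $\e\sigma_{n_1}\to\omega$. By $(*)$ there is a limit of norm one, with $u=\theta=0$ on the plates, and with $p=\rho+\theta$ it satisfies
$$i\omega\rho+\operatorname{div}u=0,\qquad i\omega u+\nabla p=0,\qquad\tfrac32i\omega\theta+\operatorname{div}u=0 .$$
If $\omega\ne0$, then $p=\frac52\theta$ and $\frac53(p''-|k|^2p)+\omega^2p=0$, with $p=p'=0$ on a plate. So the limit vanishes. If $\omega=0$, the limit has the form $\iota\tilde U$. Dividing the transform of \eqref{weak} by $\sigma_{n_1}$ shows that it is orthogonal to every $\iota U'$, so again it vanishes. This contradiction proves \eqref{freq}.

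\emph{The bound \eqref{pt}.} By linearity and the energy estimates we may assume that $g,s,r$ vanish on $(t-\tau,t)$. Consider sequences as before, with $t_n\to t$. The energies of $f_n$ and $U_n$ are nonincreasing on $(t_n-\tau,t_n)$. If $|k_n|\to\infty$, both $f_n(t_n)$ and $U_n(t_n)$ therefore tend to zero. For fixed $k$, parabolic smoothing gives $U_n(t_n)\to U(t)$ strongly, and \eqref{weak} gives $\iota^*f_n(t_n)\rightharpoonup U(t)$. The monotonicity of the energy, the convergence in $L^2_t$ and the continuity of $U$ give $\limsup\|f_n(t_n)\|_2\le\|\iota U(t)\|_2$. Expanding the square, we conclude that $f_n(t_n)\to\iota U(t)$. \epf

\section{Kinetic case: the invariant manifold}

Write $F_w=\rho_\e M+\e\sqrt Mf_w$. Since $Q(F_w,F_w)=0$, problem \eqref{BE} is equivalent to \eqref{lin} with
\begin{equation}\label{nl}
g=g_w+\Gamma(f,f+2f_w),\qquad s=s_w,\qquad r=\frac{M_\mp-\sqrt{2\pi}M}{\e\sqrt M}\,Jf,
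\end{equation}
where
$$g_w=-\frac{F_w}{T\sqrt M}\Big(\frac{|v|^2}{2T}-\frac52\Big)v\cdot\nabla\vartheta_w,\qquad s_w=\frac{F_w}{T\sqrt M}\,G\vartheta_wv_z .$$
The three orthogonality conditions of Section 3 hold exactly. Up to errors $O(\e)$ in $\|\cdot\|_\infty$, the functions $f_w,g_w,s_w$ equal
$$f_w^0=\vartheta_w\frac{|v|^2-5}2\sqrt M,\qquad g_w^0=-v\cdot\nabla f_w^0,\qquad s^0_w=G\vartheta_wv_z\sqrt M .$$
For $f\in\ker L$ one has $\Gamma(f,f)=\frac12L(f^2/\sqrt M)$ \cite{BGL}. This gives
$$\langle L^{-1}\Gamma(\iota U,\iota U+2f_w^0),\,v\cdot\nabla\iota U'\rangle=\int u\otimes u:\nabla u'+\tfrac52(\theta+\vartheta_w)u\cdot\nabla\theta' .$$
Hence \eqref{lim}, with $g=g_w^0+\Gamma(\iota U,\iota U+2f_w^0)$ and $s=s^0_w$, is the weak form of \eqref{OB}. Let $S_0(t)$ be its solution map on $H$. The next theorem holds for any $\lambda$ and any smooth $b$.

\begin{theorem}\label{conv}
Let $R>0$ and $0<t_1<t_2$. Let $\mathcal O$ be an open subset of the complexification of $H$ on which $S_0(t)$ is defined and bounded, uniformly for $0\le t\le t_2$. For small $\e$ and $0\le t\le t_2$, the map $S_\e(t)$ is defined and holomorphic on
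$$\{\|f_0\|_{(\e)}<R,\ \iota^*f_0\in\mathcal O\},$$
and it is bounded there uniformly in $\e$ and $t$. Uniformly on this set,
$$\sup_{t_1\le t\le t_2}\|S_\e(t)f_0-\iota S_0(t)\iota^*f_0\|_{(\e)}\to0\qquad\text{as }\e\to0 .$$
By the Cauchy estimates, all derivatives with respect to $f_0$ converge in operator norm, at any fixed distance from the boundary of the set.
\end{theorem}

\pf{Theorem \ref{conv}} Put
$$\|f\|_Y=\|f\|_4+\e^{3/4}\|f\|_\infty+\e^{1/4}\|P_\gamma f\|_\sim .$$
By \eqref{en}, Lemma \ref{linf} and \eqref{L4}, the solution of \eqref{lin} satisfies $\|f\|_Y\le C(\bar t^{1/8}+\e^{1/12})\cD$. By \eqref{Gam}, for $f$ in the unit ball of $Y$ the data \eqref{nl} have $\cD\le R+C$. They are also Lipschitz in $f$, from $\|\cdot\|_Y$ to $\cD$, with constant $C$.

So there is $\bar t=\bar t(R)$ such that, for small $\e$, the problem is a contraction on this ball. The fixed point $f$ is holomorphic in $f_0$, and $\sup_t\|f\|_{(\e)}\le C(1+R)$. Any solution with $\e^{3/4}\|f\|_\infty\le\frac12$ lies in the unit ball of $Y$ on short intervals. Thus $f$ is unique in that class, and $S_\e$ has the semigroup property. The same contraction, with the norm $\|\iota U\|_4$, yields $U=S_0(\cdot)\iota^*f_0$.

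Let $\tilde U$ solve \eqref{lim} with the data \eqref{nl} of $f$. Lemma \ref{lconv} gives $\|f-\iota\tilde U\|_4=o(1)$. The estimates for \eqref{lim} give
$$\sup_t\|\iota(\tilde U-U)\|_2+\bar t^{-1/8}\|\iota(\tilde U-U)\|_4\le C(\|f-\iota U\|_4+\e).$$
For small $\bar t$ it follows that $\|f-\iota U\|_4\to0$, and that $\tilde U-U\to0$ in $C_tH$.

By \eqref{L4} and \eqref{Gam}, the data \eqref{nl} satisfy $\cD_2(t-\tau,t)\le C(\tau^{1/8}+\e^{1/6})$. In \eqref{pt} let first $\e\to0$ and then $\tau\to0$. This gives $\|f(t)-\iota U(t)\|_2\to0$, uniformly for $t$ bounded away from $0$. For such $t$ we also have $\e^{2/3}\|f(t)\|_\infty\le C\e^{1/6}$, by Lemma \ref{linf}, while $\|\iota U(t)\|_\infty\le C$ by smoothing.

This proves the theorem up to time $\bar t$. At that time $\|f\|_{(\e)}\le\|\iota U\|_2+o(1)$, which is bounded by hypothesis. So the argument can be repeated on finitely many overlapping intervals of fixed length, using the Lipschitz continuity of $S_0(t)$ on each of them. \epf

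The norm of $\cX$ depends on $\e$. We therefore need the center manifold theorem for maps with constants that do not depend on the space. We include the standard proof.

\begin{lemma}\label{graph}
Let $E$ be finite-dimensional, and let $B$ be the closed ball of radius $r_1$ in a Banach space. On $E\times B$, with the maximum norm, let $\Phi(\phi,y)=(\phi,0)+\mathcal R(\phi,y)$, where
$$\|\mathcal R\|\le r_1/2,\qquad\|D\mathcal R\|\le1/10,\qquad\|D^2\mathcal R\|\le C_2 .$$
Then the points that have an infinite backward orbit form the graph of a $C^{1,1}$ function $h:E\to B$. On this graph $\Phi$ induces a diffeomorphism $\Psi$ of $E$. A linearized backward orbit along the graph is tangent to it if it grows at most like $2^n$.

The forward orbit of $(\phi,y)$ is, at step $n$, within $C2^{-n}\|y-h(\phi)\|$ of an orbit on the graph. The $C^1$-distance between the pairs $(h,\Psi)$ of two such maps is at most $C$ times the $C^1$-distance between the maps. The constant $C$ and the Lipschitz constant of $Dh$ depend only on $C_2$.
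\end{lemma}

\pf{Lemma \ref{graph}} Write $\mathcal R=(\mathcal R^1,\mathcal R^2)$. A backward orbit $p_{-n}=(\phi_{-n},y_{-n})$ with $\phi_0=\phi$ is a solution of
$$\phi_{-n}=\phi-\sum_{i=1}^n\mathcal R^1(p_{-i}),\qquad y_{-n}=\mathcal R^2(p_{-n-1}),\qquad n\ge0,$$
and it grows at most linearly. The right-hand side is a contraction, with constant at most $2/5$, for each of the norms $\sup2^{-n}\|p_{-n}\|$ and $\sup4^{-n}\|p_{-n}\|$. The same is true of its linearization.

The first norm gives a unique orbit, and we put $h(\phi)=y_0$. It also shows that $h$ is $1$-Lipschitz, and that the linearized equation has a unique solution. A change $e$ of $\phi$ moves $p_{-n}$ by $O(2^n|e|)$, so the error of the linearization is $O(4^n|e|^2)$. The second norm then shows that $h\in C^{1,1}$, with derivative given by the linearized orbit. In the same way, a change of $\mathcal R$ of size $\eta_1$ in $C^1$ moves $p_{-n}$ by $O(2^n\eta_1)$, and moves the linearized orbit by $O(4^n\eta_1)$.

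The graph is invariant, and $\Psi(\phi)=\phi+\mathcal R^1(\phi,h(\phi))$ has a $\frac{10}9$-Lipschitz inverse. Along a forward orbit, $d_n=\|y_n-h(\phi_n)\|$ satisfies $d_{n+1}\le d_n/5$ and $|\phi_{n+1}-\Psi(\phi_n)|\le d_n/10$. Hence $\Psi^{-n}(\phi_n)$ converges, and the orbit of its limit is the required one. \epf

Positivity is obtained by estimating the negative part, in the spirit of the Arkeryd--Nouri argument used in \cite{AEMN}.

\begin{lemma}\label{pos}
Let $\e$ be small, and let $f$ be a real solution with $\sup_t\|f\|_{(\e)}\le C$. If $f$ is defined for all $t\in\R$, or if $F(0)\ge0$, then $F\ge0$.
\end{lemma}

\pf{Lemma \ref{pos}} We have $|F-\rho_\e M|\le C\e^{1/3}\sqrt M/w$ pointwise. So the collision frequency of $F$ is at least $c\nu$, the incoming boundary values are positive, and the negative part $F^-$ is supported in $|v|\ge R_\e$, where $R_\e\to\infty$. Put $\mathsf n(t)=\sup wM^{-1/2}F^-(t)$.

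The gain term satisfies $Q^+(F,F)\ge-2Q^+(F^+,F^-)$. By \eqref{Kb} and \eqref{Gam},
$$wM^{-1/2}Q^+(F^+,F^-)\le C\Big(\eta_1+C_{\eta_1}\int_{|v|\ge R_\e}\frac{dv}w+\e^{1/3}\nu\Big)\mathsf n .$$
Choose first $\eta_1$ and then $\e$ small, and integrate along the characteristics. This gives
$$\mathsf n(t)\le Ce^{-c(t-t_0)/\e^2}\mathsf n(t_0)+\tfrac12\sup_{[t_0,t]}\mathsf n .$$
Take $t_0=0$, or let $t_0\to-\infty$. In both cases $\mathsf n=0$. \epf

\pf{Theorem \ref{main}} Take $\ell$ and $b$ from Theorem \ref{fluid}. The present variable $U$ differs from that of Section 2 by a constant rescaling of the temperature and a fixed shift of type $+$ and size $O(\delta)$. So we may keep the notation $E,\Pi,\cM_0$. Split $f=\iota\phi+y$, with $\phi=\Pi\iota^*f$. The norm $\max(|\phi|,\|y\|_{(\e)})$ is equivalent to $\|f\|_{(\e)}$, uniformly in $\e$.

\emph{Reduction to finite dimension.} For $\delta=0$, the point $U=0$ is stationary. By the spectral gap and smoothing,
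$$\|\iota DS_0(t)(0)\iota^*-\iota\Pi\iota^*\|_{\cX\to\cX}\le Ce^{-ct},\qquad t\ge1,$$
uniformly in $\e$. Consider the maps
$$\mathcal R_0=\iota S_0(t_1)\iota^*-\iota\Pi\iota^*,\qquad\mathcal R_\e=S_\e(t_1)-\iota\Pi\iota^* .$$
Fix $t_1$ large, then $r_1$ small, and then $\delta$ small. This makes $\|D\mathcal R_0\|$ and $\|\mathcal R_0\|/r_1$ as small as we wish on the ball of radius $2r_1$. We may also assume that $\iota\cM_0$ lies in the ball of radius $r_1/2$.

Theorem \ref{conv} applies on a complex ball of fixed radius around $0$, with $t_2=2t_1$. It shows that $\mathcal R_\e-\mathcal R_0\to0$ in $C^2$ on the ball of radius $2r_1$. Multiply both maps by a cutoff function of $\phi/r_1$ that equals $1$ for $|\phi|\le r_1$ and $0$ for $|\phi|\ge2r_1$. Lemma \ref{graph} then gives pairs $(h_\e,\Psi_\e)$ and $(h_0,\Psi_0)$ whose difference tends to zero in $C^1$. The map $\Psi_0$ does not depend on $\e$.

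The points of $\iota\cM_0$ have bounded backward orbits, so they lie on the graph of $h_0$. Along $\cM_0$, the linearized backward orbits tangent to the center manifold of Section 2 grow at a rate $O(\delta^2)$. They are therefore tangent to this graph. Thus, along $\Pi\cM_0$, the derivative of $\Psi_0$ coincides with that of the time $t_1$ map of the reduced field of Section 2. So $\Pi\cM_0$ is an attracting normally hyperbolic manifold for $\Psi_0$.

By (A), $\Psi_\e$ has such a manifold $C^1$-close to $\Pi\cM_0$. Let $\cM_\e\subset\cX$ be its lift to the graph of $h_\e$. It is parametrized by embeddings $e_\e:\cM\to\cX$ with $e_\e-e_0\to0$ in $C^1$, where $e_0$ parametrizes $\iota\cM_0$. Statement (iii) holds, with the functionals $\Pi\iota^*$.

\emph{Attraction and invariance.} By Lemma \ref{graph} and (A), the iterates of $S_\e(t_1)$ attract a neighborhood of $\cM_\e$ of fixed radius. They do so exponentially, with asymptotic phase and with constants independent of $\e$. These orbits stay in the region where the cutoff equals $1$. Theorem \ref{conv} gives a uniform Lipschitz bound at intermediate times.

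For $t\in[t_1,2t_1]$, the set $S_\e(t)\cM_\e$ is within $o(1)$ of $\iota S_0(t)\cM_0=\iota\cM_0$. It is mapped onto itself by $S_\e(t_1)$, so by the attraction it is contained in $\cM_\e$. Since $S_\e(t_1)$ is a bijection of $\cM_\e$, it follows that every $S_\e(t)$, $t\ge0$, is a bijection of $\cM_\e$. Hence the solutions on $\cM_\e$ are defined for all real $t$. Together with Lemma \ref{pos}, this gives the positivity in (i) and all of (ii), once the flow on $\cM_\e$ is identified.

\emph{The vector field.} We average in time, as in \cite{Ha}. Identify $\Pi\cM_0$ with $\cM$, and let $\delta^2X_0$ be the vector field on it. Then $X_0\in C^2$ and $\|X_0-X\|_{C^1}<\eta$. Let $\varpi$ be the nearest point projection of $E$ on this manifold, which is $C^2$ near it. Let $\chi\ge0$ be a smooth function of integral $1$, supported in $(t_1,t_1+\tau)$. Put
$$I_\e(f)=\int\chi(t)\,\Pi\iota^*S_\e(t)f\,dt,\qquad\alpha_\e=\varpi\circ I_\e ,$$
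and define $I_0,\alpha_0$ in the same way with $\iota S_0(t)\iota^*$.

The map $\alpha_0\circ e_0$ is the time $t_1$ map of $\delta^2X_0$, which preserves $X_0$, followed by a map that tends to the identity in $C^2$ as $\tau\to0$. Fix $\tau$ so small that $\alpha_0\circ e_0$ is a diffeomorphism and $\tilde X_0=(\alpha_0\circ e_0)_*X_0$ satisfies $\|\tilde X_0-X\|_{C^1}<\eta$. By Theorem \ref{conv}, $\alpha_\e\circ e_\e\to\alpha_0\circ e_0$ in $C^1$. So for small $\e$ the map $\alpha_\e:\cM_\e\to\cM$ is a diffeomorphism, and we let $j_\e$ be its inverse.

By the semigroup property, along any solution $f(t)$ on $\cM_\e$,
$$\frac d{dt}\alpha_\e(f)=-D\varpi(I_\e(f))\int\chi'(t')\,\Pi\iota^*S_\e(t')f\,dt' .$$
Composed with $j_\e$, the right-hand side defines a $C^1$ vector field $\delta^2X_\e$ on $\cM$. By Theorem \ref{conv} it converges in $C^1$ to the same expression at $\e=0$, which is $\delta^2\tilde X_0$. Therefore $\|X_\e-X\|_{C^1}<\eta$ for small $\e$, and the proof is complete. \epf

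\begin{thebibliography}{99}\small
\bibitem{AEMN} L. Arkeryd, R. Esposito, R. Marra, A. Nouri, Stability for Rayleigh--Benard convective solutions of the Boltzmann equation, Arch. Ration. Mech. Anal. 198 (2010); arXiv:0812.3720.
\bibitem{BGL} C. Bardos, F. Golse, D. Levermore, Fluid dynamic limits of kinetic equations I, J. Stat. Phys. 63 (1991).
\bibitem{BU} C. Bardos, S. Ukai, The classical incompressible Navier--Stokes limit of the Boltzmann equation, Math. Models Methods Appl. Sci. 1 (1991).
\bibitem{BFO} P. Bella, E. Feireisl, F. Oschmann, Rigorous derivation of the Oberbeck--Boussinesq approximation revealing unexpected term, Comm. Math. Phys. 403 (2023).
\bibitem{CIP} C. Cercignani, R. Illner, M. Pulvirenti, The Mathematical Theory of Dilute Gases, Springer, 1994.
\bibitem{DGLM} B. Desjardins, E. Grenier, P.-L. Lions, N. Masmoudi, Incompressible limit for solutions of the isentropic Navier--Stokes equations with Dirichlet boundary conditions, J. Math. Pures Appl. 78 (1999).
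\bibitem{DWZ} R. Duan, Y. Wang, Z. Zhang, The Boltzmann equation with time-periodic boundary temperature, arXiv:1807.07267.
\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim, R. Marra, Stationary solutions to the Boltzmann equation in the hydrodynamic limit, Ann. PDE 4 (2018).
\bibitem{F1} N. Fenichel, Persistence and smoothness of invariant manifolds for flows, Indiana Univ. Math. J. 21 (1971).
\bibitem{F2} N. Fenichel, Geometric singular perturbation theory for ordinary differential equations, J. Differential Equations 31 (1979).
\bibitem{Gl} R. Glassey, The Cauchy Problem in Kinetic Theory, SIAM, 1996.
\bibitem{GW} J. Guckenheimer, R. F. Williams, Structural stability of Lorenz attractors, Publ. Math. IH\'ES 50 (1979).
\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, Arch. Ration. Mech. Anal. 197 (2010).
\bibitem{GJZ} Y. Guo, J. Jung, F. Zhou, Strong diffusive limit of the Boltzmann equation with Maxwell boundary condition, arXiv:1809.06763.
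\bibitem{Ha} D. Hart, On the smoothness of generators, Topology 22 (1983).
\bibitem{He} D. Henry, Geometric Theory of Semilinear Parabolic Equations, Lecture Notes in Math. 840, Springer, 1981.
\bibitem{HPS} M. Hirsch, C. Pugh, M. Shub, Invariant Manifolds, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{JM} N. Jiang, N. Masmoudi, Boundary layers and incompressible Navier--Stokes--Fourier limit of the Boltzmann equation in bounded domain I, arXiv:1510.02977.
\bibitem{KP} R. E. Kelly, D. Pal, Thermal convection with spatially periodic boundary conditions: resonant wavelength excitation, J. Fluid Mech. 86 (1978).
\bibitem{Lo} E. N. Lorenz, Deterministic nonperiodic flow, J. Atmos. Sci. 20 (1963).
\bibitem{Ma} N. Maslova, Nonlinear Evolution Equations: Kinetic Approach, World Scientific, 1993.
\bibitem{Me} R. Medina, The Boltzmann equation with non-isothermal Maxwell boundary conditions, arXiv:2604.13572.
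\bibitem{MPP} C. Morales, M. J. Pacifico, E. Pujals, Robust transitive singular sets for 3-flows are partially hyperbolic attractors or repellers, Ann. of Math. 160 (2004).
\bibitem{NS} The Navier--Stokes equations are chaotic, preprint, arXiv:2612.09214.
\bibitem{Po} P. Pol\'a\v cik, Complicated dynamics in scalar semilinear parabolic equations in higher space dimension, J. Differential Equations 89 (1991).
\bibitem{RT} D. Ruelle, F. Takens, On the nature of turbulence, Comm. Math. Phys. 20 (1971).
\bibitem{SZ} E. Siggia, A. Zippelius, Pattern selection in Rayleigh--B\'enard convection near threshold, Phys. Rev. Lett. 47 (1981).
\bibitem{SRC} S. Stefanov, V. Roussinov, C. Cercignani, Rayleigh--B\'enard flow of a rarefied gas and its attractors I, II, Phys. Fluids 14 (2002).
\bibitem{Va} S. Vakulenko, Strange attractors for Oberbeck--Boussinesq model, arXiv:1901.01254.
\bibitem{Yu} V. I. Yudovich, On the origin of convection, J. Appl. Math. Mech. 30 (1966).
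\end{thebibliography}

\end{document}
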